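\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,enumitem}
\usepackage[british]{babel}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\e}{\mathrm{e}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\prob}[1]{\mathbb{P}\left[#1\right]}

\title{Perfect $1$-factorisations of locally tree-like expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $1$-factorisation of a graph is perfect if every two of its matchings form a Hamilton cycle. Wormald conjectured that random regular graphs of fixed degree $d\ge3$ have perfect $1$-factorisations, and Glock, Lichev and Sgueglia asked whether a spectral condition can replace randomness. We prove that it can, in every degree and with an arbitrarily small spectral gap, as long as short cycles do not cluster: for fixed $d\ge3$ and $\lambda<d$ there is $C$ such that every $(n,d,\lambda)$-graph of even order whose cycles of length at most $C\log\log n$ are more than $C\log\log n$ apart has a perfect $1$-factorisation. This contains Wormald's conjecture and applies to explicit Ramanujan graphs.

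The proof plants an absorber which merges cycles in one pair of matchings without affecting any other pair. The matchings are then obtained by a randomised rounding procedure, which we analyse on the universal cover and transfer to the graph using the local lemma.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{$1$-factorisation} of a regular graph is a decomposition of its edges into perfect matchings. Any two of these matchings form a disjoint union of even cycles, and the $1$-factorisation is \emph{perfect} if this union is always a single cycle. Throughout, the number $n$ of vertices is even. The subject goes back to the following problem of Kotzig~\cite{Kot}.

\begin{conj}\label{conj:K}
The complete graph $K_n$ has a perfect $1$-factorisation whenever $n\ge4$ is even.
\end{conj}

The known infinite families are those with $n-1$ prime~\cite{Kot} or $n/2$ prime~\cite{And}, and Cheng and Sgueglia~\cite{CS} found $n-o(n)$ pairwise Hamiltonian matchings for all even $n$. At the other end of the density range, Wormald~\cite{Wor} proposed the following.

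\begin{conj}\label{conj:W}
Let $d\ge3$ be fixed. With high probability, a uniformly random $d$-regular graph of even order has a perfect $1$-factorisation.
\end{conj}

Random regular graphs are Hamiltonian~\cite{RW}, have $1$-factorisations~\cite{Jan,MRRW} and, for even $d$, decompose into Hamilton cycles~\cite{KW}. Conjecture~\ref{conj:W} asks for much more, since each edge has to lie on $d-1$ of the Hamilton cycles. For the binomial random graph, Glock and Sgueglia~\cite{GS} located the threshold for any fixed number of pairwise Hamiltonian matchings, and Glock, Lichev and Sgueglia~\cite{GLS} determined the hitting time. In that setting most edges are left unused, and can serve as a reservoir.

Recall that an \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices in which all adjacency eigenvalues but the largest have absolute value at most $\lambda$. For large $d$ and small $\lambda/d$, such graphs are Hamiltonian~\cite{DMMPS} and have $1$-factorisations~\cite{FJ,FFMYZ}. Hamiltonicity is also known under weaker expansion when the degree grows~\cite{BJ}, and there is a criterion for bipartite graphs of girth $\omega(\log\log n)$ in~\cite{EDC}. Glock, Lichev and Sgueglia~\cite[Section~5]{GLS} asked whether $(n,d,\lambda)$-graphs, with suitable parameters, have perfect $1$-factorisations. We show that they do if they are locally tree-like in a weak sense.

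\begin{theorem}\label{thm:main}
For every $d\ge3$ there is $C$ such that the following holds. Let $n$ be even, $0<\gamma\le1$ and $g\ge C\log(\gamma^{-1}\log n)$. Let $G$ be an $(n,d,d-\gamma)$-graph in which any two distinct cycles of length at most $g$ are at distance more than $g$. Then $G$ has a perfect $1$-factorisation.
\end{theorem}

Thus girth of order $\log\log n$ suffices when the gap is constant, or even inverse polylogarithmic, and logarithmic girth suffices when the gap is a small negative power of $n$. The degree need not be large.

\begin{cor}\label{cor:main}
Conjecture~\ref{conj:W} holds. Moreover, in each fixed degree, all but finitely many of the non-bipartite Ramanujan graphs of Lubotzky, Phillips and Sarnak have perfect $1$-factorisations.
\end{cor}

Indeed, with high probability a random $d$-regular graph has $\lambda\le2\sqrt{d-1}+o(1)$ by Friedman's theorem~\cite{Fri}, and has at most one cycle in each ball of radius $\frac15\log_{d-1}n$ (see~\cite[Section~2.4]{Bor}). The graphs of~\cite{LPS} have even order and logarithmic girth.

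Neither the cycle condition nor the bound on the smallest eigenvalue can simply be omitted from Theorem~\ref{thm:main}. A cubic graph with a constant gap may have a bridge, and then it has no $1$-factorisation. A bipartite graph of degree at least three whose order is divisible by four has no perfect one, as one sees from the signs of the matchings viewed as permutations.

\paragraph{Plan of the paper.} After an outline of the argument, Section~\ref{sec:prelim} fixes notation and collects some tools. Section~\ref{sec:template} describes a partially coloured graph, which Section~\ref{sec:embed} embeds in $G$. Sections~\ref{sec:match} and~\ref{sec:last} extend its colouring and prove Theorem~\ref{thm:main}. Section~\ref{sec:end} lists what remains open.

\subsection{Proof outline}

We think of the matchings as colours $1,\dots,d$. Since every edge must be used, there is no reservoir, and all later corrections have to be prepared in advance.

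The first ingredient is a \emph{switch}: a small graph with two colourings, such that passing from one to the other merges two cycles in a chosen pair of colours and has no effect on the number of cycles in any other pair. Many switches, strung together, form an \emph{absorber}. It reduces our task to finding a $1$-factorisation in which every two-coloured cycle visits a prescribed, well-distributed set of vertices.

We find the matchings one at a time. If $G$ were a tree, a two-coloured path in a random colouring would behave like a random walk, and would soon hit the prescribed set. To imitate this, we plant \emph{routers}, which can correct any choices made at certain vertices called \emph{ports}. We may therefore ignore the matching constraints at the ports. We then round a fractional perfect matching along random trails, each of which runs from a port to a port. These trails are short and rarely come back near themselves. Hence the rounding is a local procedure which is unlikely to notice that $G$ is not a tree, and the local lemma applies.

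Eigenvalues are used only when planting the absorber and the routers. Afterwards we maintain a weaker property, which survives down to degree two: from every edge far from the planted graph, each relevant target can be reached by a short walk with the correct colours.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Graphs.} Colourings are proper edge-colourings with colours in $[d]=\{1,\dots,d\}$. A vertex \emph{sees} the colours of its edges. An \emph{$ab$-path} or \emph{$ab$-cycle} alternates between colours $a$ and $b$. \emph{All walks are non-backtracking.} We write $q=d-1$.

\medskip\noindent\textbf{Asymptotics.} Fix $d$ and put $h=\log(\gamma^{-1}\log n)$. If Theorem~\ref{thm:main} fails, there is a sequence of counterexamples with $g/h\to\infty$. We thus consider a sequence of graphs $G$ satisfying the hypotheses with $g/h\to\infty$, and prove the conclusion for all late terms. Implicit constants, and positive constants $c$ which may change from line to line, depend only on $d$. We write $a\ll b$ for $a/b\to0$, and omit inessential rounding.

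Call a cycle \emph{short} if its length is at most $g$. A breadth-first search shows that a ball of radius $g/10$ contains at most one cycle. Consequently,
\begin{equation}\label{eq:three}
\text{for $j\le g/10$, any two vertices are joined by at most three walks of length $j$.}
\end{equation}
So balls of radius $j\le g/10$ have at least $q^j/3$ vertices. In particular $n\to\infty$ and $g=O(\log n)=\e^{O(h)}$. Let $L$ be the least odd integer exceeding $\e^{2h}$, fix integers
\[
h\ll r\ll r_0\ll D\ll R_1\ll R_2\ll\dots\ll R_d\ll S\ll g,
\]
and put $\rho=q^{-D}$.

\paragraph{The local lemma.} We use the following standard consequence of the asymmetric local lemma (see~\cite[Chapter~5]{AS}).

\begin{lemma}\label{lem:LLL}
Consider finitely many events, each determined by a non-empty set of at most $Q$ variables from an independent family. If, for every variable, the probabilities of the events using it sum to at most $1/(4Q)$, then with positive probability no event occurs.
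\end{lemma}

\paragraph{Random walks.} The \emph{uniform walk} chooses each step uniformly among the $q$ possibilities. Its transition matrix $\Pi$, indexed by directed edges, is doubly stochastic.

\begin{lemma}\label{lem:mix}
Uniformly over $j\ge L/10$ and directed edges $e,f$, we have $\Pi^j(e,f)=(1+o(1))/(dn)$.
\end{lemma}
\begin{proof}
Lubetzky and Peres~\cite[Section~3.1]{LP} showed that $q\Pi$ is unitarily similar to a block-diagonal matrix with one block $(q)$, blocks $(\pm1)$, and a triangular $2\times2$ block for each non-trivial eigenvalue $\mu$ of $G$, whose diagonal entries are the roots of $\theta^2-\mu\theta+q$. These roots have modulus at most $q(1-c\gamma)$, and all entries are bounded. So the entries of $\Pi^j$ are within $O(j(1-c\gamma)^j)=o(1/n)$ of $1/(dn)$.
\end{proof}

A set of vertices is \emph{thin} if every ball of radius $D$ contains $\e^{O(h)}$ of them. A random walk, which is allowed to stop, is \emph{diffuse} if, conditionally on its past, it follows any given continuation of length $\ell$ with probability $O(\e^{-c\ell})$. The uniform walk is diffuse with $c=\log q$.

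\begin{lemma}\label{lem:thin}
Let $Y$ be thin and $0\le s\le D$. A diffuse walk with constant $c$ is within distance $s$ of $Y$ after exactly $j$ steps with probability at most $\e^{O(h+s)-c\min\{j,D\}}$.
\end{lemma}
\begin{proof}
A ball of radius $D+s$ is covered by $\e^{O(s)}$ balls of radius $D$. So a ball of radius $D$ contains $\e^{O(h+s)}$ vertices within distance $s$ of $Y$. Condition on all but the last $\min\{j,D\}$ steps and apply~\eqref{eq:three}.
\end{proof}

\paragraph{Equalising two pairings.} Let $\mu_0,\mu_1$ be two partitions of a finite set into pairs, and let $x,z$ be partners in neither. To \emph{join} $x$ and $z$ is to delete them and, in each $\mu_i$, to pair up their former partners. If the pairs are the ends of disjoint paths, this describes the effect of connecting $x$ to $z$ by a new path, and no cycle is created. The next observation is a variant of one by Glock and Sgueglia~\cite[Section~3]{GS}.

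\begin{lemma}\label{lem:join}
A sequence of joins makes $\mu_0$ and $\mu_1$ equal, leaving one pair for each component of $\mu_0\cup\mu_1$. If $\mu_0\ne\mu_1$, then just before the last join they differ on exactly four points.
\end{lemma}
\begin{proof}
Joining two points at distance two on a cycle of $\mu_0\cup\mu_1$ shortens this cycle by two. Repeat until each cycle has become a common pair.
\end{proof}

\section{The template}\label{sec:template}

An \emph{ear} is a path of length $L$ or $L+1$ between two existing vertices, with new internal vertices. It is \emph{odd} if its length is $L$. A graph is \emph{built from} a graph $H$ if it has maximum degree at most $d$ and arises from $H$ in $O(1)$ steps. Each step adds either pendant edges, or internally disjoint ears, or isolated vertices. The latter are called \emph{spare}, and their number must be at most a constant times the current order. Every step multiplies the order by $O(L)$.

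\subsection{The absorber}

\begin{lemma}\label{lem:abs}
Let $W$ be a set of vertices, called \emph{hubs}, and let $\phi\colon W\to[d]$ take a value in $\{d-1,d\}$ an even number of times. There are a coloured graph $B$ built from $W$ and sets $V_{ab}\subseteq V(B)$, for $a<b$, such that:
\begin{enumerate}[label=\upshape\textbf{A\arabic*}]
\item\label{A1} each hub $w$ sees exactly the colours other than $\phi(w)$, and every other vertex sees both or neither of $d-1$ and $d$;
\item\label{A2} $V_{ab}$ contains all hubs with $\phi(w)\in\{a,b\}$, and meets every $ab$-path of length $d^2$ in $B$;
\item\label{A3} if a $d$-regular graph has a $1$-factorisation extending the colouring of $B$ in which every $ab$-cycle meets $V_{ab}$, for all $a<b$, then it has a perfect $1$-factorisation.
\end{enumerate}
\end{lemma}

\begin{proof}
Two vertices which each see exactly one of $i,j$ can be connected by an ear coloured alternately $i$ and $j$, since both parities are available. Call this an \emph{$ij$-ear}. For any other pair of colours, an $ij$-ear neither connects two alternating paths nor closes an alternating cycle.

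We first construct an \emph{$ab$-switch}. Take a third colour $a'$ and connect two spare vertices by three odd ears, coloured $a,b,\dots,a$, then $b,a',\dots,b$, and $a',a,\dots,a'$. This is state $0$. In state $1$ the two colours on each ear are interchanged. Both colourings are proper and have no two-coloured cycle, and each vertex sees the same colours in both. Attach coloured pendant edges so that every vertex of the three ears sees all $d$ colours.

For each pair $\{i,j\}$ and each state, the maximal $ij$-paths pair up the leaves whose edge has colour $i$ or $j$. Call the two pairings $\mu_0,\mu_1$. For $\{a,b\}$ they are different, as is seen at the leaves of colour $a$ along the second ear. Perform the joins of Lemma~\ref{lem:join} by adding $ij$-ears, for every pair $\{i,j\}$, but omit the last join for $\{a,b\}$. The resulting graph is the switch. Neither state has a two-coloured cycle. The maximal two-coloured paths pair up their ends in the same way in both states, except for two $ab$-paths, whose four ends are paired differently. Call these two paths of state $0$ the \emph{upper} and the \emph{lower} path. Thus, inside any $1$-factorisation, changing the state preserves the number of $ij$-cycles for $\{i,j\}\ne\{a,b\}$, and merges the $ab$-cycles through the upper and the lower path if these are distinct.

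For each hub $w$ and each $b\ne a=\phi(w)$, take a new $ab$-switch in state $0$, and connect $w$ to an end of its lower path by an alternating ear starting with colour $b$. Now process the pairs $\{a,b\}$ in turn, finishing with $\{d-1,d\}$. Call a maximal $ab$-path a \emph{hub path} if it ends at a hub. Each hub path has only one such end, and contains a lower path and no upper path of an $ab$-switch. String all other maximal $ab$-paths with at least one edge into a single path, the \emph{spine}, using $ab$-ears. For the last pair, also close the spine into a cycle, and connect the other ends of the hub paths in pairs; their number is even. Let $V_{ab}$ consist of the vertices of the spine and of the hub paths.

This defines $B$, and \ref{A1} holds. Just after $\{a,b\}$ is processed, no edge of colour $a$ or $b$ avoids $V_{ab}$. Each later round lengthens the longest $ab$-path avoiding $V_{ab}$ by at most two, which gives \ref{A2}. In the situation of \ref{A3}, one $ab$-cycle contains the spine, and hence the upper paths of all $ab$-switches. Every other $ab$-cycle contains a hub path, and hence the lower path of an $ab$-switch. Changing the state of one such switch for each of these cycles, and for each pair of colours, gives a perfect $1$-factorisation.
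\end{proof}

\subsection{Routers}

The first router serves a single matching.

\begin{lemma}\label{lem:router1}
For every set $P=\{p_1,\dots,p_s\}$ with $s\ge2$ even, there is a graph $Q$ built from $P$, with all degrees two or three and degree two on $P$, such that $Q-P'$ has a perfect matching for every $P'\subseteq P$ of even size.
\end{lemma}
\begin{proof}
Take triangles $p_iu_iv_i$ for $i\le s$ and edges $v_iu_{i+1}$ for $i<s$. Given $P'$, go through the triangles in order. Use $v_iu_{i+1}$ if the number of vertices of the $i$-th triangle which still need to be covered is odd, and then match the remaining zero or two. As $3s-|P'|$ is even, the last triangle needs no outgoing edge. Finally, replace every edge by an odd ear. The interior of such an ear can be perfectly matched together with both of its ends or with neither.
\end{proof}

The second router serves the last two colours. It is made from absorbing paths of a familiar kind (compare~\cite{KO}).

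\begin{lemma}\label{lem:router2}
For every set $P=\{p_1,\dots,p_s\}$ with $s\ge2$, there are a graph $Q$ built from $P$, with leaves $p_1,\dots,p_s,w_1,\dots,w_s$, and a non-empty family of \emph{admissible} colourings of $Q$ with colours $d-2,d-1,d$, such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item in each admissible colouring there is no two-coloured cycle, every $w_i$ sees $d-1$, and the colours $d-1,d$ form $s$ paths, from $w_i$ to $p_i$, which cover $V(Q)$;
\item from any admissible colouring one can pass to another one so that the colour seen by $p_i$ changes precisely for $p_i$ in any given subset of $P$ of even size.
\end{enumerate}
\end{lemma}
\begin{proof}
Connect two spare vertices $x,y$ by odd ears $xu_1\dots u_{L-1}y$ and $xv_1\dots v_{L-1}y$, which form a cycle $O$, and by an ear $I$ of even length. A \emph{state} selects one of the two perfect matchings of $O$. The selected edges, together with $I$, pair up the $u_j$: in one state as $u_1u_2,u_3u_4,\dots$, and in the other as $u_2u_3,\dots,u_{L-1}u_1$, where the last pair is connected through $I$. By Lemma~\ref{lem:join} we can add ears so that, in both states, we get a single path through all the $u_j$, with the same two ends. Do the same for the $v_j$. Changing the state moves $I$ from one of these two paths to the other. Since $I$ has an odd number of vertices, both lengths change parity.

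Take $s-1$ such gadgets. Using further ears, form a path from a spare vertex $w_i$ through the $v$-path of gadget $i-1$ and the $u$-path of gadget $i$ (where these exist) to $p_i$. Given the states, colour this path alternately $d-1,d,\dots$ from $w_i$, and give colour $d-2$ to the unselected edges. Changing the state of gadget $i$ changes the colours at $p_i$ and $p_{i+1}$, which proves~(ii). A two-coloured cycle would use colour $d-2$, and so would be one of the cycles $O$. But the selected edges at $x$ and $y$ have different colours, because $I$ has even length.
\end{proof}

\subsection{Assembling the template}

We start from the short cycles of $G$ and from $2d-3$ non-empty classes $Y_1,\dots,Y_{d-2}$, $Z_1,\dots,Z_{d-1}$ of isolated vertices, called \emph{roots}. The sizes of the classes are chosen in Section~\ref{sec:embed}.

For $t\le d-2$, let $P_t$ be $Z_t$ together with at most one spare vertex, so that $|P_t|$ is even. Build $Q_t$ from $P_t$ by Lemma~\ref{lem:router1}, and attach a pendant \emph{port edge} to each vertex of $P_t$. Attach also a pendant edge to every other vertex of degree two in $Q_{d-2}$. All these edges are uncoloured. Let $P_{d-1}$ consist of the leaves of the last-mentioned edges, of $Z_{d-1}$, and of at most one spare vertex, so that $|P_{d-1}|$ is even. Build $Q_{d-1}$ from $P_{d-1}$ by Lemma~\ref{lem:router2}, and give it an admissible colouring. Write $Q^\circ$ for the set of its vertices other than the $w_i$. Colour each short cycle using exactly three colours.

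Next, attach coloured pendant edges:
\begin{itemize}[noitemsep]
\item at each vertex of $Q_t$ with $t\le d-2$, one of each colour in $[t-1]$;
\item at each vertex of $Q^\circ$, one of each colour in $[d-2]$ which it does not yet see;
\item at each vertex of a short cycle, one of each colour which it does not yet see.
\end{itemize}
The new leaves are hubs, with $\phi$ equal to the colour of their edge. The $w_i$ are hubs with $\phi=d-1$, and the roots in $Y_a$ are hubs with $\phi=a$. The number of the $w_i$ is even, as is the number of pendant edges of colour $d-1$ or $d$ at each short cycle. So we may add the absorber $B$ of Lemma~\ref{lem:abs}.

Let $K$ be the union of $B$, $Q_{d-1}$, the short cycles, and the pendant edges of the last two kinds. It is fully coloured, and every vertex of $K$ outside $P_{d-1}$ sees both or neither of $d-1,d$. For $a<b$, let $X_{ab}$ consist of $V_{ab}$, $Q^\circ$, the vertices of the short cycles, and the vertices of all $Q_t$ with $a<t\le d-2$.

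\begin{lemma}\label{lem:finish}
Suppose that $G$ contains the graph just constructed, and has a $1$-factorisation extending its colouring, possibly with another admissible colouring on $Q_{d-1}$. If every $ab$-cycle meets $X_{ab}$, for all $a<b$, then $G$ has a perfect $1$-factorisation.
\end{lemma}
\begin{proof}
By \ref{A2} and \ref{A3}, it suffices to show that an $ab$-cycle meeting $X_{ab}\setminus V_{ab}$ contains a hub with $\phi\in\{a,b\}$. If it meets $Q_t$ with $a<t\le d-2$, it uses a pendant edge of colour $a$. If it meets a short cycle, it has to leave it by a pendant edge. Suppose it meets $Q^\circ$. For $a=d-1$ it contains some $w_i$. For $a\le d-2$ it uses a pendant edge of colour $a$, since otherwise it would stay among the vertices of degree three in $Q_{d-1}$, contrary to Lemma~\ref{lem:router2}(i).
\end{proof}

Prescribing edges disturbs the degrees around them. To repair this we define graphs $K=A_{d-1}\subseteq A_{d-2}\subseteq\dots\subseteq A_1$. Call an edge \emph{$t$-open} if it is uncoloured or has colour at least $t$. Every vertex will have at most $d-t+1$ such edges in $A_t$. Given $A_{t+1}$, put $m=d-t+1$ and obtain $A_t$ as follows.
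\begin{enumerate}[label=(\arabic*)]
\item Add $Q_t$ with all the edges attached to it above. Then add uncoloured pendant edges until each vertex of $A_{t+1}$ and of $Q_t$ has exactly $m$ edges which are $t$-open.
\item Each vertex of $A_{t+1}$ which does not see $t$ has received a new pendant edge. Select one, and attach $m-1$ uncoloured pendant edges to its other end. Let $N_t$ be the matching formed by the selected edges and the edges of colour $t$, and put $U_t=V(N_t)\cup V(Q_t)$.
\item As $|U_t|$ is even, an even number of $t$-open edges leave $U_t$. An even number of them are port edges of $Q_t$. The others end in distinct new leaves, which we connect in pairs by uncoloured odd ears, the \emph{balancing ears} of step $t$.
\end{enumerate}
The \emph{template} is $A=A_1$. It is built from the short cycles and the roots, and each $A_t$ is an induced subgraph of it. For $j\in\{d-1,d\}$, let $N_j$ be the set of edges of colour $j$.

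Finally, each root gets a \emph{tail}, which is a path of length less than $d$ starting at the root. For a root in $Z_s$ with $s\le d-2$, begin with its port edge, and call the other end $v_s$. For a root in $Z_{d-1}$, let $v_{d-1}$ be the root itself. For a root in $Y_a$, begin with its edge in $N_a$ followed by one of the edges attached in~(2), and call the end $v_a$. Having reached $v_{t+1}$ with $t\ge1$, continue to a vertex $v_t$ along a pendant edge of step $t$ which is not in $N_t$. Such an edge exists: a root in $Z_{d-1}$ receives one pendant edge, which is not selected, and in all other cases $v_{t+1}$ has degree at most two in $A_{t+1}$ while $m\ge4$. The last vertex $v_1$, the \emph{tip}, has degree at most two in $A$.

\section{Embedding the template}\label{sec:embed}

A subgraph $H\subseteq G$ is \emph{$R$-convex} if every walk of length at most $R$ with both ends in $H$ uses only edges of $H$. Once $A$ is embedded, a directed edge is \emph{safe} if its head is at distance more than $r$ from $A$.

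\begin{prop}\label{prop:embed}
For suitable sizes of the classes of roots, $A$ embeds in $G$, fixing the short cycles, so that:
\begin{enumerate}[label=\upshape\textbf{E\arabic*}]
\item\label{E1} $A$ is thin and $r$-convex;
\item\label{E2} for every class of roots, every safe edge $e$ and either parity, there is a walk of that parity and of length at most $5D$ which starts with $e$ and meets $A$ only in its last vertex, this being the tip of a root in the class.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Placing the roots.} Choose a constant $C_0$ so that the order of $A$ is at most $L^{C_0}$ times the number of roots and vertices on short cycles. Label the directed edges of $G$ independently: with each class of roots with probability $\rho$, as spare with probability $\rho L^{C_0+1}$, and otherwise not at all. By Chernoff's bound, with high probability the heads of the labelled edges form a thin set. Keep a labelled edge if it is at distance more than $2r_0$ from all other labelled edges and all short cycles.

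Fix a label, of probability $p$, and let $F$ be the set of kept edges with this label. The short cycles form a thin set, so Lemma~\ref{lem:thin} and $r_0\ll D$ show that $\Pi^{3D}(e,F)$ has mean $(1+o(1))p$ for each $e$. The indicators of the events $f\in F$ split into $\e^{O(r_0)}$ independent families, and $\sum_f\Pi^{3D}(e,f)^2\le3\rho^3$ by~\eqref{eq:three}. By Hoeffding's inequality, applied to each family, a deviation of $\rho/L$ from the mean has probability at most $\exp(-\rho^{-1/2})$. We may thus assume that, for all labels and all $e$,
\begin{equation}\label{eq:dom}
\Pi^{3D}(e,F)=(1+o(1))p.
\end{equation}
Summing over $e$ gives $|F|=(1+o(1))pdn$. Take one root for each kept edge labelled with its class. The $g/10$-neighbourhoods of the short cycles are disjoint, so these cycles have $o(\rho n)$ vertices in total. Hence there are more spare edges than spare vertices.

Let $A^0$ consist of the spare vertices and the part of $A$ within distance $d$ of the roots and the short cycles. Its components are trees of bounded size, and short cycles with trees of bounded size attached. Place the latter around the short cycles of $G$, and the spare vertices at heads of kept spare edges. Place the tree around each root so that the tip is the head of the corresponding kept edge, and this edge is not used. This is possible as $G$ is locally a $d$-regular tree there and the tip has degree less than $d$. The image of $A^0$ is thin and $r_0$-convex, and $A^0$ contains all edges of $A$ at the tips.

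\medskip\noindent\textbf{Adding the ears.} The rest of $A$ is added in $O(1)$ steps, in which some ears are now shorter by at most $2d$. For \ref{E1} it is enough to show the following: if the current image $H$ is thin and $R$-convex, and $h\ll R'\ll R\le r_0$, then the next step can be embedded so that the result is thin and $R'$-convex. Pendant edges can be placed on arbitrary unused edges, at a cost of two in convexity. So consider a step which adds ears.

Put $s=R/10$ and choose $R'\ll s'\ll s$. For each end of each ear, choose a path of length $s$, called a \emph{stub}, which leaves $H$ at the correct vertex. Use distinct first edges. By convexity the stubs are disjoint outside $H$, and their union with $H$ is $R/2$-convex. Their outer ends form a thin set and are at mutual distance at least $2s$. The ball of radius $s$ about an outer end meets this union only in the corresponding stub.

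We connect the outer ends one pair at a time. For a given pair, let $x_0\dots x_\ell$ be uniformly random among the walks of the required length $\ell=(1+o(1))L$ which continue both stubs without backtracking. Call it \emph{good} if
\begin{enumerate}[label=(\alph*),noitemsep]
\item it stays at distance more than $s'$ from the outer ends of all other stubs;
\item $x_j$ is at distance more than $R'$ from the graph embedded so far, for $s'/3\le j\le\ell-s'/3$;
\item $x_i$ and $x_j$ are at distance more than $R'$ whenever $j-i\ge s'/3$.
\end{enumerate}
By Lemma~\ref{lem:mix}, up to a factor $1+o(1)$ in all probabilities, the first $\ell-L/10$ steps from either end form a uniform walk, and the first $L/10$ steps from the two ends form independent uniform walks. Suppose that the graph embedded so far is thin. Condition (a) is automatic within $s$ steps of either end, and (c) is automatic if both $i$ and $\ell-j$ are less than $s'/3$. In all other cases Lemma~\ref{lem:thin} bounds the probability of a violation by $\e^{O(s')}q^{-s}$ for (a), and by $\e^{O(R')}q^{-s'/3}$ for (b) and (c). There are $\e^{O(h)}$ cases, so the walk is good with probability $1-o(1)$. We choose it conditionally on being good.

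A good walk is a path with new internal vertices, and adding it preserves $R'$-convexity. Indeed, suppose that a walk of length at most $R'$, possibly zero, connects $x_j$ to another vertex of the construction without using its edges. If that vertex is $x_i$, then $|j-i|<s'/3$ by (c). If it is an old vertex, then $x_j$ is within $s'/3$ steps of an outer end by (b), and by (a) for the earlier walks the old vertex lies on the corresponding stub. In both cases we obtain a short cycle not contained in $H$, which is impossible.

It remains to maintain thinness. Let $W_j$ be the matrix counting walks of length $j$ between vertices, let $W=\sum_{j\le D}W_j$, and let $\chi$ be the indicator vector of the outer ends. The $W_j$ are polynomials in the adjacency matrix, so they commute. The expected number of uniform walks from the outer ends which, at time $j$, lie in the ball of radius $D$ about $z$ is therefore at most
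\[
q^{-j}(WW_j\chi)(z)=q^{-j}(W_jW\chi)(z)\le2\|W\chi\|_\infty=\e^{O(h)},
\]
by~\eqref{eq:three}. Thus the conditional expectations of the numbers of vertices which our walks put in this ball sum to at most some $\mu=\e^{O(h)}$, and each of these numbers is at most $2L$. By the usual exponential moment bound, their sum exceeds $2\mu+4L\log n$ with probability at most $n^{-2}$. Running the process until this happens for some ball, we see that with high probability it never does. This proves \ref{E1}.

\medskip\noindent\textbf{Reaching the tips.} Let $F$ be the set of kept edges of the given class, and let $\ell\in\{D,D+1\}$. By Lemma~\ref{lem:thin}, the uniform walk from a safe edge avoids $A$ during its first $\ell$ steps with probability $1-o(1)$. By~\eqref{eq:dom}, with probability $(1+o(1))\rho$ it does so and takes step $\ell+3D$ along $F$. As the edges of $F$ are not in $A$, any earlier visit to $A$ must then occur more than $r$ steps before the end. Applying Lemma~\ref{lem:thin} twice, the walks with such a visit have total probability at most $3D\cdot\e^{O(h)}\rho\cdot\e^{O(h)}q^{-r}=o(\rho)$. This proves \ref{E2}.
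\end{proof}

From now on $A\subseteq G$ is fixed. Each $A_t$ is an induced subgraph of $G$.

\section{Constructing the perfect matchings}\label{sec:match}

At \emph{time} $t$ we have disjoint perfect matchings $M_1,\dots,M_{t-1}$, and $G_t$ is the graph of the remaining edges.

A \emph{task} is a triple $(a,b,Y_a)$ with $a<b$ and $a\le d-2$, or a triple $(d-1,d,Z_s)$. The former is \emph{active} at time $t$ if $t\le b$, and the latter if $t\le\min\{s,d-2\}$. A \emph{route} at time $t$, for a task with first entries $a,b$, is a walk whose edges are labelled alternately $a$ and $b$, so that edges with a label $i<t$ lie in $M_i$ and all others lie in $G_t$. It is \emph{complete} if it avoids $A$ until it arrives at the tip of a root in the given class, then follows the tail to the root, and its last edge has label $a$. We maintain two properties.
\begin{enumerate}[label=\upshape\textbf{I\arabic*}]
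\item\label{I1} For each $i<t$, the edges of $M_i$ in $A_{i+1}$ are exactly the edges of colour $i$.
\item\label{I2} For each active task, every route consisting of one safe edge extends to a complete route of length at most $R_t$.
\end{enumerate}
They hold at time $1$ by \ref{E2}. The aim of this section is the following induction step.

\begin{prop}\label{prop:step}
If \ref{I1} and \ref{I2} hold at time $t\le d-2$, then $G_t$ has a perfect matching $M_t$ such that they hold at time $t+1$ and:
\begin{enumerate}[label=\upshape(\roman*)]
\item for each $i<t$, every cycle of $M_i\cup M_t$ meets $X_{it}$;
\item if $t=d-2$, the non-trivial components of $G_{d-1}-E(K)$ are paths, called \emph{segments}, with ends in $P_{d-1}$ and at most $2\e^{R_{d-1}}$ vertices. A walk of length at most $S/2$ which avoids the short cycles and has both ends on one segment is contained in that segment.
\end{enumerate}
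\end{prop}

We first record that the prescribed edges cannot carry an alternating walk very far.

\begin{lemma}\label{lem:runs}
Let $i<j$, and let $M_i$ satisfy \ref{I1}. A walk which avoids $X_{ij}$ and alternates between $M_i$ and $N_j$ has length $O(1)$.
\end{lemma}
\begin{proof}
Each edge of $M_i$ in the interior of the walk joins two vertices of $A_{i+1}$, so it has colour $i$. Its ends lie in $K$ or in some $Q_s$ with $i<s\le d-2$, and the latter is excluded. As $K$ is induced, all but $O(1)$ edges of the walk form a walk in $K$ with colours $i,j$. This walk avoids $X_{ij}$, so it lies in $B$, and \ref{A2} applies.
\end{proof}

Fix $t\le d-2$, and put $m=d-t+1\ge3$ and $T=\e^{R_{t+1}}$. By \ref{I1}, the $t$-open edges of $A_t$ lie in the $m$-regular graph $G_t$, and so they include all edges of $G_t$ at $U_t$. Give weight $0$ to the edges of $G_t$ meeting $U_t$, except for the port edges of $Q_t$. Give weights $2,0,2,\dots,0,2$ along the balancing ears of step $t$, and weight $1$ to all other edges of $G_t$. Let $\Gamma$ be the graph on $V(G)\setminus U_t$ formed by the edges of positive weight, where port edges are regarded as having only one end. The weights at every vertex of $\Gamma$ sum to $m$.

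A vertex of $\Gamma$ is \emph{ordinary} if it is not on a balancing ear of step $t$, in which case it has $m$ edges of weight $1$. All vertices outside $A_t$ are ordinary, as are the ends of the port edges of $Q_t$ in $\Gamma$. Among any three consecutive vertices of a path in $\Gamma$, one is ordinary.

A perfect matching of $\Gamma$ uses an even number of port edges, since $n$ and $|U_t|$ are even. By Lemma~\ref{lem:router1}, it can be extended by $N_t$ and edges of $Q_t$ to a perfect matching $M_t$ of $G_t$, which satisfies \ref{I1}. So it remains to choose a perfect matching of $\Gamma$.

\subsection{Rounding on the universal cover}

Fix a large constant $k$. Replace each edge of $\Gamma$ of weight $w$ by two opposite arcs of value $2^{k-1}w/m$. By integrality of flows, we can round each value up or down while keeping the in- and out-sums at all vertices of $\Gamma$ equal to $2^{k-1}$. Adding opposite arcs gives positive integers $x_0(e)$ with sum $2^k$ at every vertex. On edges of weight $1$ they are all equal if $m$ is a power of two. Otherwise they are within $2$ of $2^k/m$, which is far from every power of two. In either case, for all $j$,
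\begin{equation}\label{eq:power}
\text{if $f,f'$ have weight $1$ and $x_0(f')\ge2^j$, then $x_0(f)\ge2^j$.}
\end{equation}

Let $G^\circ$ be $G$ without the vertices of its short cycles, and let $\TT$ be the forest formed by the universal covers of its components. Distinct vertices of $\TT$ with the same image are at distance more than $g$. We lift all our sets, graphs and weights to $\TT$, and keep their names.

On $\TT$ we perform $k$ rounds of halving, starting from $x=x_0$. This is a randomised form of the Euler splitting used for edge-colouring bipartite multigraphs~\cite{Gab,Alo}. Suppose that $x$ has sum $2\nu$ at each vertex of $\Gamma$. Take $y(e)=\min\{x(e),2\nu-x(e)\}$ copies of each edge $e$. At each vertex the number of copies is even, and no edge has more than half of them. So we may choose, uniformly and independently at each vertex, a pairing of the copies in which no two copies of the same edge are paired. The pairings link the copies into \emph{trails}. These are paths in $\TT$, and can end only in port edges. Give each trail, independently, one of its two alternating assignments of signs $\pm1$, and set
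\[
x'(e)=\tfrac12\big(x(e)+\text{the sum of the signs of the copies of $e$}\big).
\]
Then $x'$ is integral, $0\le x'\le x$, and $x'$ has sum $\nu$ at each vertex. After $k$ rounds we have a perfect matching of the lift of $\Gamma$. Let $M$ be its union with $N_t$.

The \emph{record} of a vertex consists of its pairings and the signs of its copies in all rounds; it is empty outside $\Gamma$. In a forest, different pairs at a vertex belong to different trails. Hence the records can be generated outwards from any vertex. On entering $v$ along $e$, we go through the rounds, choose the pairing at $v$ afresh, keep the known signs on the copies of $e$, and sign the other pairs by fair coins. In particular, given the records on a subtree, the branches leaving it are independent.

\begin{lemma}\label{lem:steer}
Let $v$ be a vertex of $\TT$ in $\Gamma$, let $e$ be any edge at $v$, and let $f\ne e$ be an edge of $\Gamma$ at $v$. Condition on the records on the other side of $e$.
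\begin{enumerate}[label=\upshape(\alph*),noitemsep]
\item If $e\notin M$, then $f\in M$ with probability at least $c$.
\item If $v$ is ordinary, then any given copy of $e$, in any round, is paired at $v$ with a copy of $f$ with probability at least $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $O(1)$ possible records, so it suffices to show that the probabilities are positive. Set $x(e)=0$ if $e$ is not in $\Gamma$. In one round, every integral outcome $0\le x'\le x$ at $v$ with sum $\nu$ and the prescribed value $x'(e)$ is possible. Indeed, such an outcome satisfies $|2x'-x|\le y$, so it is given by signs which sum to zero and extend those on $e$. As no edge has more than half of the copies, Hall's theorem pairs the positive copies with negative copies of other edges.

We may therefore take $x'(f)=\min\{x(f),\nu-x'(e)\}$ in every round. If $e\notin M$, then always $x'(e)<\nu$, so $f$ keeps a positive value to the end. This proves (a). In the round considered in (b) we have $0<x(e)<2\nu$, and either $x$ vanishes at $v$ outside $e,f$, or $x(f)=x_0(f)$. In the first case, copies of $e$ must be paired with copies of $f$. In the second, \eqref{eq:power} shows that every third edge has value less than $\nu$, and hence has fewer than half of the copies. So a pair formed by copies of $e$ and $f$ extends to a permitted pairing.
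\end{proof}

Say that $M$ \emph{respects} a route if it contains exactly those of its edges which have label $t$. A respected route at time $t$ is a route at time $t+1$, with $M$ in the role of $M_t$. Consider a lifted complete route of length at most $R_t$ for an active task other than $(d-1,d,Z_t)$. Its edges in $A_t$ are respected automatically: they meet $U_t$, and only the last edge of a route to $Y_t$ has label $t$ or lies in $N_t$. Every other edge starts at an ordinary vertex, where we can apply Lemma~\ref{lem:steer}(a) to this edge or to a third one. Hence, given the records behind its first edge,
\begin{equation}\label{eq:respect}
\text{if the first edge is respected, the whole route is with probability at least $c^{R_t}$.}
\end{equation}

A \emph{strand} is a path in $\TT$ of one of the following kinds:
\begin{enumerate}[label=(\arabic*),noitemsep]
\item a trail of some round;
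\item for some $i<t$, a maximal path of $M_i\cup M$ avoiding $X_{it}$;
\item if $t=d-2$, a maximal path of $G_t-M-E(K)$ avoiding $Q_t$ and $P_{d-1}$.
\end{enumerate}
Each vertex lies on $O(1)$ strands.

\begin{lemma}\label{lem:strand}
Given the records on a subtree, a strand leaving this subtree is a diffuse walk. It continues for at least $T/3$ steps with probability at most $\exp(-\sqrt T)$.
\end{lemma}
\begin{proof}
Call a step \emph{branching} if, given the records so far, it has two possible outcomes of probability at least $c$. We show that there is a branching step among any $O(1)$ consecutive ones. A trail branches at every ordinary vertex, by Lemma~\ref{lem:steer}(b). A strand of kind (2) branches whenever it enters a vertex of $\Gamma$ along $M_i$, by Lemma~\ref{lem:steer}(a), and otherwise it continues along $N_t$; now use Lemma~\ref{lem:runs}. A strand of kind (3) branches at every ordinary vertex, and whenever it enters a vertex of $\Gamma$ along an edge of weight $0$. The latter happens immediately after each visit to $U_t$. So all strands are diffuse.

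By Lemma~\ref{lem:thin}, after $D$ steps a strand has ended or is on a safe edge with probability at least $1/2$. From a safe edge, \ref{I2} provides a complete route for $(d-1,d,Z_t)$, $(i,t,Y_i)$ or $(d-1,d,Z_{d-1})$, according to the kind of the strand. By Lemma~\ref{lem:steer}(b) or~\eqref{eq:respect}, with probability at least $c^{R_t}$ the strand follows this route until it ends. Thus it ends within any block of $2R_t$ steps with conditional probability at least $c^{R_t}/2$, and $R_t\ll\log T$.
\end{proof}

A safe edge of $\TT$ is \emph{stuck} if it violates \ref{I2} at time $t+1$.

\begin{lemma}\label{lem:stuck}
Given the records on any path ending at its head, a safe edge is stuck with probability at most $\exp(-T^c)$.
\end{lemma}
\begin{proof}
Put $J=R_{t+1}/2$ and reveal also the records at distance less than $J$ from the head. Fix a task active at time $t+1$, and a label which makes the edge a route at that time. Extend this route by $J$ steps, choosing uniformly among the permitted edges and stopping if we meet $A$. Every step with the larger label $b$ has at least two choices. Indeed, $b\ge t+1$, the graph $G_{t+1}$ is $(m-1)$-regular, and if both labels exceed $t$ then activity forces $m\ge4$. So this walk is diffuse. By Lemma~\ref{lem:thin}, with probability $1-o(1)$ it avoids $A$ and ends with a safe edge. Hence at least $\e^{cJ}$ different extensions do so.

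At most one of them ends on the given path. By \ref{I2} at time $t$, the last edge of each of the others begins a complete route at time $t$. These lie in different unrevealed branches, so by~\eqref{eq:respect} they are respected independently, each with probability at least $c^{R_t}$. One success suffices, and $R_t\ll J$.
\end{proof}

\subsection{Returning to the graph}

Two vertices of $\TT$ are \emph{linked} if they are at distance at most $S$, or at distance at most $T$ on a common strand. Let $\Lambda_j(v)$ be the set of vertices reachable from $v$ by at most $j$ links. For bounded $j$ it has size $\e^{O(S)}$. A vertex $u$ belongs to $\Lambda_j(v)$ if and only if the path $[v,u]$ can be cut into at most $j$ links. So $\Lambda_j(v)$ is a subtree, and whether it contains $u$ depends only on the records on $[v,u]$.

Write $\Lambda(v)=\Lambda_{2k+4}(v)$. Call $v$ \emph{fine} if every strand meeting $\Lambda(v)$ has length less than $T$, no stuck edge has its head in $\Lambda(v)$, and the projection to $G$ is injective on $\Lambda(v)$.

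\begin{lemma}\label{lem:fine}
Every vertex of $\TT$ is fine with probability at least $1-\e^{-cg}$.
\end{lemma}
\begin{proof}
A strand meeting $\Lambda(v)$ has its vertex closest to $v$ in $\Lambda(v)$, and leads away from $v$ in both directions from there. Sum over the vertices $u$ of $\TT$, conditioning each time on the records on $[v,u]$. By Lemmas~\ref{lem:strand} and~\ref{lem:stuck}, the first two conditions fail with probability at most $\e^{O(S)}\exp(-T^c)\le\e^{-g}$.

Suppose that distinct $u,u'\in\Lambda(v)$ have the same image. One of them, say $u'$, is more than $g/2$ beyond the point where $[v,u]$ and $[v,u']$ separate. Let $u''\in\Lambda(v)$ be the vertex $g/3$ steps before $u'$. The pair $(u,u'')$ determines $u'$, since two candidates would have the same image and be at distance less than $g$. As $S\ll g$, the path $[u'',u']$ contains a piece of a strand of length at least $cg$. Given the records on $[v,u]\cup[v,u'']$, this has probability $O(g\e^{-cg})$ by Lemma~\ref{lem:strand}. There are only $\e^{O(S)}$ pairs in $\Lambda(v)$, which finishes the proof.
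\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Give each vertex $v$ of $G^\circ$ an independent variable $\xi_v$. If $v\in\Gamma$, it specifies a uniformly random permitted pairing for every round and every possible vector of values at $v$, and a uniformly random sign for each potential copy of a port edge at $v$ in every round. Order these potential copies in $G$, and let a finite trail take its signs from whichever of its two ends comes first. If every vertex of $\TT$ gets its own independent variable of this kind, and extra coins decide ties and infinite trails, we obtain exactly the process studied above.

The record of a vertex $u$ can be computed recursively: to find the signs at $u$ in some round, follow the trails through $u$ to their ends, computing the previous round at each vertex on the way. If these trails are shorter than $T$, this visits only $\Lambda_k(u)$. The \emph{test} at $v\in\TT$ computes in this way the records within distance $R_{t+1}$ of $v$ and along the strands through $v$. It reads the variable of every vertex it visits, starting with $v$. It stops and fails as soon as it has followed a strand for $T$ steps, or is about to visit a second vertex with the same image. It also fails if an edge with head $v$ is stuck, or if the projection is not injective on the $S$-neighbourhood of a strand through $v$.

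The test involves only $\Lambda_{k+2}(v)$. So it succeeds if some vertex of $\Lambda_{k+2}(v)$ is fine. Crucially, it never reads two variables above the same vertex of $G^\circ$. Its entire run therefore has the same distribution whether the variables on $\TT$ are independent or are pulled back from $G^\circ$. In the second case the run is the same for all lifts of a vertex, and defines a test at that vertex of $G^\circ$.

Fix $w\in V(G^\circ)$ and a lift $\tilde w$. The deck transformations act freely and transitively on each fibre, and preserve the law of the process with independent variables. Hence
\begin{align*}
\sum_{v\in V(G^\circ)}\prob{\text{the test at $v$ fails and reads }\xi_w}
&\le\sum_{v\in V(\TT)}\prob{\text{the test at $v$ fails},\ v\in\Lambda_{k+2}(\tilde w)}\\
&\le\e^{O(S)}\,\prob{\tilde w\text{ is not fine}}\le\e^{-cg}.
\end{align*}
Regard each possible failing run of each test as an event. It is determined by the $\e^{O(S)}$ variables which it reads. By Lemma~\ref{lem:LLL}, there is a choice of the $\xi_v$ for which all tests succeed.

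For this choice the pulled-back process is defined everywhere without extra coins, and is invariant under deck transformations. So it gives a perfect matching of $\Gamma$, which we extend to $M_t$. No edge is stuck, so \ref{I2} holds at time $t+1$. A cycle violating (i) would lift to an infinite strand.

For (ii), the vertices of $P_{d-1}$ have degree one in $G_{d-1}-E(K)$, and all others have degree zero or two. Each internal vertex of an ear of $Q_{d-2}$ is matched along its ear and has an edge to $P_{d-1}$. Hence a non-trivial component is either a path on at most five vertices, or the image of a strand of kind (3) extended by at most three vertices at each end. The last claim of (ii) follows by lifting the walk and using injectivity on the $S$-neighbourhood of the strand, or the girth of $G^\circ$ for the components of the first type.
\end{proof}

\section{The last two matchings}\label{sec:last}

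\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:step} for $t=1,\dots,d-2$, and give $M_t$ colour $t$. Only the segments remain uncoloured. Colour each of them alternately with $d-1$ and $d$, choosing between the two possibilities uniformly and independently. This is proper except possibly at $P_{d-1}$. We claim that, with positive probability, every $ij$-cycle with $i\le d-2<j$ meets $X_{ij}$.

For such $i,j$, a \emph{candidate} is a walk avoiding $X_{ij}$ whose edges lie alternately in $M_i$ and in the union of $N_j$ with the segments. Its \emph{weight} is $2^{-\ell}$, where $\ell$ is its number of segment edges. This is the probability that it is followed by the random walk which alternates in this way, chooses uniformly between the two segment edges whenever there is a choice, and stops at $X_{ij}$. That walk is diffuse by Lemma~\ref{lem:runs}. Put $T'=\e^{R_d}$. Using \ref{I2} at time $d-1$ for the task $(i,j,Y_i)$, we see as in Lemma~\ref{lem:strand} that the walk lasts for $T'/2$ steps with probability at most $\exp(-\sqrt{T'})$.

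Call a candidate \emph{bad} if its segment edges lie on distinct segments and
\begin{itemize}[noitemsep]
\item either its length is $T'$,
\item or it is shorter, begins and ends with edges of $M_i$, and has both ends on one segment.
\end{itemize}
In the second case its length exceeds $S/2$, by Proposition~\ref{prop:step}(ii). In particular, every bad candidate has a segment edge. Its weight is the probability of the event that all its segment edges receive colour $j$.

Cut a bad candidate through a given vertex into two walks starting at that vertex. There are $O(T'^2)$ choices for their lengths and for which of them starts in $M_i$, and the weight is the product of the two weights. In the first case, one part has length at least $T'/2$. In the second, one part has length at least $S/4$ and must end on a segment determined by the other part. By diffuseness and~\eqref{eq:three}, applied to the last $S/4$ steps, this has probability $O(\e^{R_{d-1}-cS})$. So the bad candidates meeting a given segment, over all $i,j$, have total weight at most $\e^{O(R_d)-cS}\le1/(4T')$. By Lemma~\ref{lem:LLL}, we can avoid all the corresponding events.

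Suppose that an $ij$-cycle avoids $X_{ij}$, and go round it repeatedly. By Lemma~\ref{lem:runs} we meet segment edges. Choose two occurrences of edges of the same segment which are as close as possible. The walk between them is a bad candidate or contains one, and the corresponding event occurs. This contradiction proves the claim.

Every vertex now has exactly one edge of colour $d-1$, except for those vertices of $P_{d-1}$ where the colouring is improper, which have zero or two. As $n$ is even, the number of these exceptions is even. By Lemma~\ref{lem:router2}, passing to another admissible colouring of $Q_{d-1}$ removes them all, and gives a $1$-factorisation of $G$. Every recoloured edge meets $Q^\circ$, so no $ab$-cycle avoiding $X_{ab}$ is created.

Thus every $ab$-cycle meets $X_{ab}$. For $b\le d-2$ this is Proposition~\ref{prop:step}(i), and for $a\le d-2<b$ it is the claim. A cycle in colours $d-1,d$ which avoids $X_{d-1,d}$ contains no segment, so it lies in $B$, contrary to \ref{A2}. Lemma~\ref{lem:finish} now gives a perfect $1$-factorisation.
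\end{proof}

\section{Concluding remarks}\label{sec:end}

Theorem~\ref{thm:main} answers the question of Glock, Lichev and Sgueglia for graphs of bounded degree whose short cycles are far apart. Our proof needs this condition because the rounding procedure explores at least polylogarithmically many vertices, and must be unlikely to find a cycle among them. We do not know whether a sufficiently large constant girth, depending on $d$ and $\gamma$, is enough. Nor do we know whether the condition can be dropped when $\lambda/d$ is small.

It is natural to expect an analogue for bipartite expanders with $n\equiv2\pmod4$. There the ports would have to satisfy a balance condition rather than a parity condition, and a switch would have to merge three cycles at a time. So both the routers and the absorber would need to change.

Finally, the method does not reach Conjecture~\ref{conj:K}. It uses vertex-disjoint switches for all $\binom d2$ pairs of colours, and there is no room for these once $d$ is much larger than $\sqrt n$.

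\end{document}
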